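\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\E}{\mathcal E}

\begin{document}

\title{Uniqueness and a regularity criterion for the weak solutions to the compressible Navier--Stokes system with bounded initial density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the isentropic Navier--Stokes system on the three-dimensional torus. The initial velocity is in $W^{1,2}$ and the initial density is merely bounded, so jumps and vacuum are allowed. For $\gamma>3/2$ we show that all finite energy weak solutions coincide on an initial time interval. They continue to coincide as long as one of them has bounded density and satisfies a Serrin condition, and the latter is not needed if $\lambda<7\mu$. For every $\gamma>1$ we obtain uniqueness of the solutions with bounded density constructed by Danchin and Mucha, which they left open. The proof combines a relative energy inequality, in which the test velocity is corrected by the pressure, with a comparison of the densities along particle paths.
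\end{abstract}

{\bf Key words:} compressible Navier--Stokes system, weak solution, discontinuous density, weak-strong uniqueness, regularity

\tableofcontents

\section{Introduction}

The state of a viscous gas in the isentropic regime is given by its density $\vr(t,x)\ge0$ and its velocity $u(t,x)$. We take $x$ in the torus $\Omega=\mathbb R^3/\mathbb Z^3$. Starting from
\begin{equation}\label{ic}
\vr(0,\cdot)=\vr_0,\qquad (\vr u)(0,\cdot)=\vr_0u_0,
\end{equation}
these fields obey the following laws.

\medskip
\centerline{\textsc{Equation of continuity:}}
\begin{equation}\label{con}
\partial_t\vr+\Div(\vr u)=0;
\end{equation}
\centerline{\textsc{Momentum equation:}}
\begin{equation}\label{mom}
\partial_t(\vr u)+\Div(\vr u\otimes u)+\nabla p(\vr)=\Div\mathbb S(\nabla u)=:Lu;
\end{equation}
\centerline{\textsc{Constitutive relations:}}
\begin{equation}\label{cons}
p(\vr)=a\vr^\gamma,\qquad \mathbb S(\nabla u)=\mu(\nabla u+\nabla^tu)+\lambda\Div u\,\mathbb I .
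\end{equation}
The constants satisfy $a>0$, $\gamma>1$, $\mu>0$ and $2\mu+3\lambda\ge0$. We put $\nu=2\mu+\lambda$. Throughout the paper, the data are only assumed to satisfy
\begin{equation}\label{data}
0\le\vr_0\in L^\infty(\Omega),\qquad M:=\int_\Omega\vr_0>0,\qquad u_0\in W^{1,2}(\Omega;\mathbb R^3).
\end{equation}
For instance, $\vr_0$ may be the characteristic function of any set of positive measure.

\subsection{Weak solutions and relative energy}

Global \emph{finite energy weak solutions} were constructed by Lions \cite{Li} for $\gamma\ge9/5$, and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Such a solution is known to agree with a strong solution $\{r,U\}$ having the same data, see Germain \cite{Ge}, Feireisl, Jin and Novotn\'y \cite{FJN}, and, near vacuum, Feireisl and Novotn\'y \cite{FN}. The tool is the

\medskip
\centerline{\textsc{Relative energy:}}
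\begin{equation}\label{old}
\int_\Omega\Big(\frac12\vr|u-U|^2+P(\vr)-P'(r)(\vr-r)-P(r)\Big),\qquad P=\frac{p}{\gamma-1}.
\end{equation}
All these results need a spatial derivative of the density $r$, because $\nabla P'(r)$ appears in the time derivative of (\ref{old}). The functional itself is ill suited to jumps: displacing a jump by a distance $d$ makes (\ref{old}) of order $d$ rather than $d^2$.

\subsection{Discontinuous densities}

Discontinuities of the density are not smoothed out by the flow. Solutions that carry them, and yet have bounded density and a regular material acceleration, were found by Hoff \cite{H1}. Desjardins \cite{De} and Danchin and Mucha \cite{DM} obtained solutions with bounded density for data in the class (\ref{data}). Those of \cite{DM} are global on the two-dimensional torus when the bulk viscosity is large. The following is known about their uniqueness.

\begin{itemize}
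\item {\sc Lipschitz velocity.} Uniqueness holds among solutions with $\nabla u\in L^1_tL^\infty_x$ under further hypotheses, see Hoff \cite{H2} and Danchin, Fanelli and Paicu \cite{DFP}. The Lipschitz bound is obtained from extra structure of the density, such as tangential regularity. A bounded density yields only a log-Lipschitz velocity.
\item {\sc Linear pressure.} For the data (\ref{data}), uniqueness within the class of \cite{DM} is proved there when $p(\vr)=a\vr$. The case $\gamma>1$ is stated in \cite{DM} as an open question.
\end{itemize}
For recent work on heat conducting fluids with discontinuous density see \cite{FM}. To our knowledge, no result identifies an arbitrary finite energy weak solution with a solution whose density is discontinuous, even for a short time.

\subsection{Regularity criteria}

A \emph{strong} solution can be continued as long as its density is bounded and $\sqrt\vr u$ satisfies a Serrin condition, see Huang, Li and Xin \cite{HLX}. The bound on the density suffices if $\lambda<7\mu$, see Sun, Wang and Zhang \cite{SWZ}; Wen and Zhu \cite{WZ} relaxed this restriction to $\lambda<29\mu/3$.

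Feireisl, Novotn\'y and Sun \cite{FNS} showed, for the Navier--Stokes--Fourier system with data in $W^{3,2}$, how to obtain a criterion for \emph{weak} solutions. One identifies the weak solution with a local strong one by a relative entropy inequality, and then performs all estimates on the latter. We carry out their scheme for the data (\ref{data}), for which no strong solution exists in general.

\begin{itemize}
\item In Section \ref{sle} we construct a local solution $\{r,U\}$ with bounded density. The estimates are those of \cite{H1,De,DM}, with one more of the same type that bounds the acceleration in $L^\infty_x$.
\item In Section \ref{sws}, which contains the new argument, we compare any weak solution $\{\vr,u\}$ with $\{r,U\}$. We test with $U+z$ instead of $U$, where $\nu\nabla\Div z$ is the gradient of the (truncated) difference of the pressures. The bounded part of the pressure then drops out of the relative energy. The densities are compared in $W^{-1,6}$ by pairing particles with the same initial position. The weak solution is not known to have a flow, so the paths come from the superposition principle, applied to position and density together.
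\item In Section \ref{scr} we continue the local solution. For $\gamma>3/2$ the outcome is as follows.
\end{itemize}

\begin{quote}
\emph{The data (\ref{data}) determine the finite energy weak solution uniquely on some time interval. They determine it on any interval $[0,T]$ on which one weak solution has bounded density and satisfies a Serrin condition.}
\end{quote}

Several ingredients have a history. The effective viscous flux is due to Hoff \cite{H1} and Lions \cite{Li}, and the related effective velocity is used in \cite{Has,SWZ}. Fischer and Hensel \cite{FH} corrected the test velocity of a relative energy in the context of two-phase flows. Lagrangian comparison and negative norms of the density appear in \cite{H2,Lo}, and the use of maximal functions along trajectories in \cite{CD}. Time weights are combined with Osgood's lemma in \cite{DM}. For \emph{incompressible} fluids with rough density, a relative energy method was developed in \cite{CSV}.

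\section{Preliminaries, main results}

Integrals without a domain are over $\Omega$. The norms of $L^s(\Omega)$ and $W^{k,s}(\Omega)$ are denoted $\|\cdot\|_s$ and $\|\cdot\|_{k,s}$. We write
\[
\|f\|_{-1,6}=\sup\Big\{\int f\varphi:\ \|\varphi\|_{1,6/5}\le1\Big\},\qquad
\langle v,w\rangle=\int\mathbb S(\nabla v):\nabla w ,
\]
so that $\langle v,v\rangle\ge\mu\|\nabla v\|_2^2$. The operator $\Delta^{-1}$ removes the mean and returns a function of zero mean. The projections $\mathbb Q=\nabla\Delta^{-1}\Div$ and $\mathbb P=I-\mathbb Q$ are bounded on $L^s$ for $1<s<\infty$. The distance on $\Omega$ is $d(x,y)$, and
\[
\omega(\xi)=\xi\big(1+\log^+(1/\xi)\big).
\]
This function is nondecreasing. It satisfies $\omega(\xi\eta)\le\omega(\xi)\omega(\eta)$, and $\omega(\xi)\le N\xi+e^{-N}$ for all $N\ge1$.

Since $W^{1,6/5}\subset L^2$, duality gives
\begin{equation}\label{neg}
\|\nabla\Delta^{-1}f\|_6\le C\|f\|_{-1,6}\le C\|f\|_2,\qquad \|Ff\|_{-1,6}\le C\|F\|_{1,4}\|f\|_{-1,6}.
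\end{equation}
We also use the standard inequalities
\begin{align}
|\nabla\Delta^{-1}f(x)-\nabla\Delta^{-1}f(y)|&\le C\|f\|_\infty\,\omega(d(x,y)),\label{LL}\\
|\varphi(x)-\varphi(y)|&\le Cd(x,y)\big(\mathcal M\nabla\varphi(x)+\mathcal M\nabla\varphi(y)\big),\label{max}\\
\|v\|_{1,2}&\le C\Big(\|\nabla v\|_2+\Big|\int\vr v\Big|\Big).\label{poi}
\end{align}
In (\ref{max}), $\varphi\in W^{1,1}$ is continuous and $\mathcal M$ is the Hardy--Littlewood maximal operator, see \cite{Ha}. In (\ref{poi}), $C$ depends on $\int\vr>0$ and $\|\vr\|_{6/5}$.

\medskip\noindent
{\sc Superposition principle} \cite[Theorem 8.2.1]{AGS}. \emph{Let $m_t$, $t\in[0,T]$, be a narrowly continuous family of nonnegative measures on $\mathbb R^n$ with the same finite mass. Let $\partial_tm+\Div(\mathbf bm)=0$, where $\mathbf b$ is a Borel field with $\int_0^T\!\int|\mathbf b|^2\,dm_t\,dt<\infty$. Then there is a measure on the absolutely continuous integral curves of $\mathbf b$ whose marginal at every time $t$ is $m_t$.} The result applies to $\Omega\times\mathbb R$ by embedding $\Omega$ in $\mathbb R^6$.

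\subsection{Weak solutions and Hoff solutions}

A pair $\{\vr,u\}$ is a \emph{finite energy weak solution} on $[0,T]$ if the following holds.
\begin{itemize}
\item $0\le\vr\in C([0,T];L^1)\cap L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;W^{1,2})$, $\vr u\in C_{\rm weak}([0,T];L^{\frac{2\gamma}{\gamma+1}})$, and (\ref{ic}) is satisfied.
\item Equation (\ref{mom}) holds in the sense of distributions, and so does
\begin{equation}\label{ren}
\partial_tb(\vr)+\Div(b(\vr)u)+(\vr b'(\vr)-b(\vr))\Div u=0
\end{equation}
for every $b\in C^1[0,\infty)$ that is affine for large arguments.
\item For a.a. $\tau\in(0,T)$,
\begin{equation}\label{en}
\int\Big(\frac12\vr|u|^2+P(\vr)\Big)(\tau)+\int_0^\tau\langle u,u\rangle\,dt\le E_0:=\int\Big(\frac12\vr_0|u_0|^2+P(\vr_0)\Big).
\end{equation}
\end{itemize}
This is the class of \cite{Li,FNP}.

We call a finite energy weak solution $\{r,U\}$ a \emph{Hoff solution} on $[0,T]$ if
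\begin{equation}\label{h1}
r\in L^\infty((0,T)\times\Omega),\qquad U\in L^\infty(0,T;W^{1,2}),
\end{equation}
and the acceleration $A=\partial_tU+U\cdot\nabla U$ is a function satisfying $rA=LU-\nabla p(r)$ and
\begin{equation}\label{h2}
\sqrt rA\in L^2(0,T;L^2),\quad t^{1/2}A\in L^2(0,T;W^{1,2}),\quad t^{3/4}A\in L^2(0,T;L^\infty).
\end{equation}
No derivative of $r$ and no lower bound on $r$ is required.

\subsection{Main results}

\begin{Theorem}\label{T1}
Let $\gamma>1$ and let the data satisfy (\ref{data}).

{\rm(i)} There is a Hoff solution on some interval $[0,T_0]$. The time $T_0>0$ depends only on the constants in (\ref{cons}), on $M$, and on upper bounds for $\|\vr_0\|_\infty$ and $\|u_0\|_{1,2}$.

{\rm(ii)} Let $\{r,U\}$ be a Hoff solution and $\{\vr,u\}$ a finite energy weak solution on $[0,T]$, with the same data. If $\gamma\le3/2$, assume in addition that
\begin{equation}\label{beta}
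\vr\in L^\infty(0,T;L^\beta)\quad\mbox{for some }\beta\in(3/2,\infty).
\end{equation}
Then $\vr=r$ and $u=U$ a.e. in $(0,T)\times\Omega$.
\end{Theorem}

For $\gamma>3/2$, condition (\ref{beta}) holds automatically with $\beta=\gamma$.

\begin{Theorem}\label{T2}
Let $\gamma>1$, and let $\{\vr,u\}$ be a finite energy weak solution on $[0,T]$ with data (\ref{data}) and with $\vr\in L^\infty((0,T)\times\Omega)$. Assume that $\lambda<7\mu$, or that
\begin{equation}\label{ser}
\sqrt\vr\,u\in L^s(0,T;L^\sigma),\qquad \frac2s+\frac3\sigma=1,\quad 3<\sigma\le\infty .
\end{equation}
Then $\{\vr,u\}$ is a Hoff solution on $[0,T]$. In particular, it is unique in the sense of Theorem \ref{T1}(ii).
\end{Theorem}

\begin{Corollary}\label{C1}
Let $\gamma>1$. On the torus of dimension two or three, the data (\ref{data}) admit at most one finite energy weak solution with $\vr\in L^\infty((0,T)\times\Omega)$ and $u\in L^\infty(0,T;W^{1,2})$. If it exists and $\gamma>3/2$, there is no other finite energy weak solution on $[0,T]$.
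\end{Corollary}

The solutions of \cite{De,DM} lie in this class, so the corollary answers the question of \cite{DM} for the pressure (\ref{cons}).

\section{Local existence}\label{sle}

\subsection{First a priori bounds}

Let $\{r,U\}$ be a Hoff solution with $r\le\bar r$. In this subsection the constants depend only on $\bar r$, $M$, $E_0$, the exponents, and the constants in (\ref{cons}). Define
\[
W=U-\nu^{-1}\nabla\Delta^{-1}p(r),\qquad F=\nu\Div U-p(r),\qquad h=1+\|rA\|_4 .
\]
Then $LW=rA$ and $F=\nu\Div W-\int p(r)$. Elliptic regularity gives, for every finite $m$,
\begin{equation}\label{ell}
\|\nabla W\|_\infty+\|F\|_{1,4}+\|\nabla U\|_m\le Ch,\qquad \|\nabla U\|_6\le C(1+\|\sqrt rA\|_2).
\end{equation}
By interpolation,
\begin{equation}\label{hint}
h\le1+Ct^{-3/8}\|\sqrt rA\|_2^{1/4}\big(t^{1/2}\|A\|_6\big)^{3/4}.
\end{equation}
Hence $h\in L^1(0,T)\cap L^2(\ep,T)$ for all $\ep>0$, and
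\begin{equation}\label{Ut}
\partial_tU=A-U\cdot\nabla U\in L^2(\ep,T;L^m)\quad\mbox{for all }m<6 .
\end{equation}

We may thus multiply the momentum equation by $U$ for $t>0$. This gives the energy equality between any two positive times. As $t\to0$ the energy tends to $E_0$, by (\ref{en}) and weak lower semicontinuity. So \emph{a Hoff solution satisfies (\ref{en}) with equality}.

Next, $\partial_tp(r)=-\Div(p(r)U)-(\gamma-1)p(r)\Div U$, whence $\|\nabla\Delta^{-1}\partial_tp(r)\|_2\le C\|U\|_{1,2}$. Therefore $W\in L^2(\ep,T;W^{2,2})\cap W^{1,2}(\ep,T;L^2)$ and
\[
\frac12\frac{d}{dt}\langle W,W\rangle=-\int rA\cdot\partial_tW
=-\int r|A|^2+\int rA\cdot\big(U\cdot\nabla U+\nu^{-1}\nabla\Delta^{-1}\partial_tp(r)\big).
\]
Put $\Phi=1+\langle W,W\rangle$. By (\ref{poi}) and (\ref{en}), $\|U\|_{1,2}^2\le C\Phi$. For $s,\sigma$ as in (\ref{ser}),
\[
\|\sqrt r\,U\cdot\nabla U\|_2\le\|\sqrt rU\|_\sigma\|\nabla U\|_2^{1-3/\sigma}\|\nabla U\|_6^{3/\sigma}.
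\]
Young's inequality and (\ref{ell}) now yield
\begin{equation}\label{E1}
\Phi'+\frac12\int r|A|^2\le C\big(1+\|\sqrt rU\|_\sigma^s\big)\Phi .
\end{equation}

\subsection{Bounds for the acceleration}

Suppose now that $\{r,U\}$ is smooth on $[0,T]$, with $0<r\le\bar r$. The constants may also depend on $\|U(0)\|_{1,2}$. With $\sigma=6$ and $s=4$, the right-hand side of (\ref{E1}) is at most $C\Phi^3$. So there is $T_1\le1$, depending on the same quantities, such that for $T\le T_1$
\begin{equation}\label{B1}
\sup_{[0,T]}\|U\|_{1,2}+\int_0^TB\,dt\le C,\qquad B:=1+\int r|A|^2 .
\end{equation}
Since $\int rA=0$, inequality (\ref{poi}) gives $\|A\|_{1,2}\le C\|\nabla A\|_2$.

A dot will denote $\partial_t+U\cdot\nabla$. Any tensor field $\mathbb T$ satisfies
\[
\partial_t\partial_j\mathbb T_{ij}+\partial_k(U_k\partial_j\mathbb T_{ij})=\partial_j\big(\dot{\mathbb T}_{ij}+\mathbb T_{ij}\Div U-\mathbb T_{ik}\partial_kU_j\big).
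\]
We apply this to $\mathbb T=\mathbb S(\nabla U)-p(r)\mathbb I$, for which $\Div\mathbb T=rA$. Using $(\nabla U)^{\textstyle\cdot}=\nabla A-\nabla U\nabla U$ and $\dot p=-\gamma p\Div U$, we get
\begin{equation}\label{Aeq}
r\dot A=LA+\Div\mathbb G .
\end{equation}
The entries of $\mathbb G$ are linear combinations of the products $\partial_iU_j\partial_kU_l$ and $p(r)\partial_iU_j$. Consequently,
\[
|\mathbb G|\le C(1+|\nabla U|^2),\qquad |\dot{\mathbb G}|\le C\big((1+|\nabla U|)|\nabla A|+1+|\nabla U|^3\big).
\]

By (\ref{ell}) and (\ref{B1}), $\|\mathbb G\|_2^2\le C(1+\|\nabla U\|_2\|\nabla U\|_6^3)\le CB^{3/2}$. Multiplying (\ref{Aeq}) by $A$ we obtain $B'+\langle A,A\rangle\le CB^{3/2}$, that is,
\[
(tB)'+t\langle A,A\rangle\le B+CB^{1/2}(tB).
\]
Gronwall's lemma gives
\begin{equation}\label{B2}
\sup_{[0,T]}tB+\int_0^Tt\|A\|_{1,2}^2\,dt\le C .
\end{equation}

Next we multiply (\ref{Aeq}) by $\dot A$ and use $\nabla\dot A=(\nabla A)^{\textstyle\cdot}+\nabla A\nabla U$. The quantity $\Psi=\frac12\langle A,A\rangle+\int\mathbb G:\nabla A$ satisfies
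\begin{align*}
\Psi'+\int r|\dot A|^2&\le C\int\Big((1+|\nabla U|)|\nabla A|^2+(1+|\nabla U|^3)|\nabla A|\Big)\\
&\le CB^{1/4}\|\nabla A\|_2\|\nabla A\|_6+CB^{3/2}\|\nabla A\|_2 .
\end{align*}
Elliptic regularity in (\ref{Aeq}) gives $\|\nabla A\|_6\le C(\|\sqrt r\dot A\|_2+\|\mathbb G\|_6)$. Moreover, $\|\nabla U\|_{12}\le C(1+\|rA\|_{12/5})\le C(1+\|rA\|_2^{3/4}\|A\|_6^{1/4})$, so that $\|\mathbb G\|_6^2\le C(1+B^{3/2}\|\nabla A\|_2)$. It follows that, for some $c>0$,
\[
\Psi'+c\|\nabla A\|_6^2\le C\big(1+B^{1/2}\|\nabla A\|_2^2+B^{3/2}\|\nabla A\|_2\big).
\]
We multiply by $t^2$ and integrate. The right-hand side is controlled by (\ref{B2}). So are the terms coming from $\Psi$, because
\[
-CB^{3/2}\le\Psi\le C(\|\nabla A\|_2^2+B^{3/2}),\qquad tB^{3/2}\le CB^{1/2}.
\]
Thus $tA$ is bounded in $L^2(0,T;W^{1,6})$. As $\|A\|_\infty^2\le C\|A\|_6\|A\|_{1,6}$, we conclude that
\begin{equation}\label{B3}
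\int_0^Tt^{3/2}\|A\|_\infty^2\,dt\le C .
\end{equation}

Finally, $\nu(\log r)^{\textstyle\cdot}=-F-p(r)$. By (\ref{ell}), (\ref{hint}), (\ref{B1}) and (\ref{B2}),
\begin{equation}\label{B4}
e^{-CT^{1/8}}\min r(0)\le r\le e^{CT^{1/8}}\max r(0).
\end{equation}

\subsection{Construction of a Hoff solution}

We use the classical local theory, see \cite{So,CCK}. Smooth data with positive density generate a smooth solution, which can be continued as long as $\|r\|_{1,4}+\|1/r\|_\infty+\|U\|_{2,2}$ stays bounded.

Let $\{r_n,U_n\}$ be the solution whose data are mollifications of $\vr_0+1/n$ and $u_0$. Take $\bar r=2\|\vr_0\|_\infty+2$, and $T_0\le T_1$ so small that $e^{CT_0^{1/8}}<2$ in (\ref{B4}). By continuity, $r_n<\bar r$ and (\ref{B1}), (\ref{B2}), (\ref{B3}), (\ref{B4}) hold uniformly in $n$, as long as the solution exists and $t\le T_0$.

It does exist up to $T_0$. Indeed, differentiating (\ref{con}) and using $\nu\nabla\Div U_n=\nabla F_n+\nabla p(r_n)$, we find
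\[
\frac d{dt}\|\nabla r_n\|_4\le C(1+\|\nabla U_n\|_\infty)\|\nabla r_n\|_4+Ch_n .
\]
The logarithmic estimate for $\nabla^2\Delta^{-1}p(r_n)$ gives $\|\nabla U_n\|_\infty\le Ch_n+C\log(e+\|\nabla r_n\|_4)$. Hence $\|\nabla r_n\|_4$ stays bounded for fixed $n$. So does $\|\nabla^2U_n\|_2\le C(B_n^{1/2}+\|\nabla r_n\|_2)$, away from $t=0$.

On each $(\ep,T_0)$, the functions $\partial_tU_n$, $\partial_tW_n$ and $\nabla^2W_n$ are bounded in $L^2_{t,x}$. The means $\int p(r_n)$ are uniformly Lipschitz in time. By the Aubin--Lions lemma, along a subsequence, $U_n\to U$ and $F_n$ converges, both strongly in $L^2((0,T_0)\times\Omega)$. Also $r_n\to r$ in $C_{\rm weak}([0,T_0];L^2)$. The limit $r$ is a bounded solution of (\ref{con}). It is therefore renormalized and belongs to $C([0,T_0];L^1)$, see \cite{DL}.

Following \cite{Li}, we subtract the equations for $r_n\log r_n$ and $r\log r$. Since $F_n$ converges strongly,
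\[
\nu\int(r_n\log r_n-r\log r)(\tau)=o(1)-\int_0^\tau\!\!\int(r_n-r)(p(r_n)-p(r))\le o(1).
\]
By strict convexity, $r_n\to r$ strongly. We can now pass to the limit in the equations, in (\ref{en}), and in the bounds (\ref{B1}), (\ref{B2}), (\ref{B3}). This proves the following.

\begin{Proposition}\label{P1}
The data (\ref{data}) generate a Hoff solution on $[0,T_0]$, with $T_0$ as in Theorem \ref{T1}(i).
\end{Proposition}

\section{Weak-strong uniqueness}\label{sws}

Let $\{r,U\}$ and $\{\vr,u\}$ be as in Theorem \ref{T1}(ii), so that (\ref{beta}) holds. Constants may now depend on both solutions and on $T$. Define $\alpha$ and $\alpha_*$ by
\[
\alpha=\frac{2\beta}{\beta-1}\in(2,6),\qquad \frac1{\alpha_*}=\frac1\alpha-\frac16 .
\]
For any field $v$ we have $\|\vr v\|_{\alpha'}\le C\|\sqrt\vr v\|_2$.

\subsection{The corrected velocity}

Let $K=3\sup r$. Fix a smooth nondecreasing function $\zeta$ with $\zeta(\xi)\le\xi$, equal to $\xi$ on $[0,K]$ and constant on $[K+1,\infty)$. Set
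\[
q=p\circ\zeta,\qquad k(\xi)=\xi q'(\xi)-q(\xi),\qquad Q(\xi)=\xi\int_0^\xi\frac{q(\eta)}{\eta^2}\,d\eta,\qquad H=P-Q .
\]
The function $Q$ is admissible in (\ref{ren}), with $\xi Q'-Q=q$ and $Q(\xi)\le C\xi$. The function $H$ is nonnegative and vanishes on $[0,K]$. As $p=(\gamma-1)(H+Q)$,
\begin{equation}\label{res}
0\le p(\xi)-q(\xi)\le C\big(H(\xi)+\xi1_{\{\xi>K\}}\big).
\end{equation}

Noting that $q(r)=p(r)$, we introduce
\[
\Theta=q(\vr)-q(r),\qquad \bar\Theta=\int\Theta,\qquad z=\nu^{-1}\nabla\Delta^{-1}\Theta,\qquad V=U+z,\qquad w=u-V .
\]
Then
\begin{equation}\label{V}
V=W+\nu^{-1}\nabla\Delta^{-1}q(\vr),\qquad \nu\Div V=F+q(\vr)-\bar\Theta .
\end{equation}
In particular, $V\in L^\infty(0,T;W^{1,2})$ and, by (\ref{ell}),
\begin{equation}\label{Vb}
\|\Div V\|_\infty+\|\nabla V\|_{\alpha_*}\le Ch .
\end{equation}
Since $LV=rA+\nabla q(\vr)$, we also have
\begin{equation}\label{Vw}
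\langle V,w\rangle=-\int rA\cdot w+\int q(\vr)\Div w .
\end{equation}

In place of (\ref{old}) we use
\[
\E(t)=\int\Big(\frac12\vr|w|^2+H(\vr)\Big)\in L^\infty(0,T).
\]
By (\ref{poi}),
\begin{equation}\label{wb}
\|w\|_{1,2}^2\le C(\langle w,w\rangle+\E),\qquad \|\vr w\|_{\alpha'}\le C\E^{1/2}.
\end{equation}

\subsection{Particle paths}

Let $m_t$ be the image of $\vr(t,x)\,dx$ under the map $x\mapsto(x,\zeta(\vr(t,x)))\in\Omega\times\mathbb R$. It is narrowly continuous in $t$. For $\psi\in C^1(\mathbb R)$, the function $b(\xi)=\xi\psi(\zeta(\xi))$ is admissible in (\ref{ren}), and $\xi b'-b=\xi^2\zeta'\psi'(\zeta)$. The resulting identities say that $m_t$ solves the continuity equation on $\Omega\times\mathbb R$ with the field
\[
\mathbf b=\big(u,\ -\vr\zeta'(\vr)\Div u\big)(t,x).
\]
This field is square integrable with respect to $dm_t\,dt$, because $\xi^3\zeta'(\xi)^2$ is bounded.

The superposition principle gives a measure on integral curves $(X_t,Z_t)$ of $\mathbf b$. For every $t$, the law of $X_t$ is $\vr(t)\,dx$ and $Z_t=\zeta(\vr(t,X_t))$ almost surely. In the same way, $\{r,U\}$ gives a measure on curves $(Y_t,\tilde Z_t)$, with $\tilde Z_t=r(t,Y_t)$.

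Both $X_0$ and $Y_0$ have law $\vr_0\,dx$. We disintegrate the two measures with respect to the initial position and take the product of the conditional measures. This yields a measure $\Pi$ of mass $M$ on quadruples $(X,Z,Y,\tilde Z)$, with the two given marginals, such that
\[
X_0=Y_0,\qquad Z_0=\tilde Z_0=\vr_0(X_0)>0\qquad\Pi\mbox{-a.e.}
\]

Let $\theta$ be the first time at which $Z_t=K$, with $\theta=\infty$ if there is none. For each $t$ we have $\vr(t,X_t)=Z_t<K$ a.e. on $\{t<\theta\}$. Thus, for every Borel function $f\ge0$,
\begin{equation}\label{push}
\int_{\{t<\theta\}}f(X_t)\,d\Pi\le K\int f,\qquad \int f(Y_t)\,d\Pi\le K\int f .
\end{equation}
In particular, for $\Pi$-a.e. quadruple, $\Div u(t,X_t)$ and $\Div U(t,Y_t)$ are integrable on $(0,\theta\wedge T)$. On this interval $Z'=-Z\Div u(t,X)$ and $\tilde Z'=-\tilde Z\Div U(t,Y)$, so $Z$ and $\tilde Z$ stay positive. Put
\[
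d_t=d(X_{t\wedge\theta},Y_{t\wedge\theta}),\qquad \ell_t=\log\frac{Z_{t\wedge\theta}}{\tilde Z_{t\wedge\theta}},\qquad
\delta(t)=\|d_t\|_{L^6(\Pi)}+\|\ell_t\|_{L^2(\Pi)} .
\]
The functions $d_t$ and $\ell_t$ are absolutely continuous, vanish at $t=0$, and are constant after $\theta$. For a.a. $t<\theta$,
\begin{equation}\label{ode}
|d_t'|\le|u(t,X_t)-U(t,Y_t)|,\qquad \ell_t'=-\Div u(t,X_t)+\Div U(t,Y_t).
\end{equation}
By (\ref{push}) and Minkowski's inequality, $\delta(t)\le C\int_0^t(\|u\|_{1,2}+\|U\|_{1,2})\le C\sqrt t$. Hence
\[
\Lambda(t)=\sup_{0<s\le t}\frac{\delta(s)}{\sqrt s}
\]
is bounded and nondecreasing.

\subsection{Estimates for the densities}

Since $\tilde Z\le K/3$, we have $\ell_t\ge\log3>1$ on $\{\theta\le t\}$. Consequently,
\begin{equation}\label{bad}
\int_{\{\vr(t)\ge K\}}\vr(t)\le\Pi\{\theta\le t\}\le\delta(t)^2 .
\end{equation}

Let $b\in C^1[0,\infty)$ vanish at $0$ and be constant for large arguments. We claim that
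\begin{equation}\label{key}
\|b(\vr)-b(r)\|_{-1,6}\le C_b\,\delta .
\end{equation}
Write $b(\xi)=\xi g(\xi)$. The functions $g$, $\xi g'$ and $\xi g^2$ are bounded on $(0,\infty)$. For smooth $\varphi$,
\[
\int(b(\vr)-b(r))\varphi=\int\Big(g(\vr(t,X_t))\varphi(X_t)-g(r(t,Y_t))\varphi(Y_t)\Big)d\Pi .
\]
By the Cauchy--Schwarz inequality and (\ref{bad}), the set $\{\theta\le t\}$ contributes at most
\[
\delta\Big(\int\vr g(\vr)^2\varphi^2\Big)^{1/2}+\delta\Big(\int rg(r)^2\varphi^2\Big)^{1/2}\le C\delta\|\varphi\|_2 .
\]
On $\{t<\theta\}$ we have $|g(Z_t)-g(\tilde Z_t)|\le C|\ell_t|$. By (\ref{max}), the integrand there is bounded by
\[
C|\ell_t||\varphi(X_t)|+Cd_t\big(\mathcal M\nabla\varphi(X_t)+\mathcal M\nabla\varphi(Y_t)\big).
\]
By H\"older's inequality, (\ref{push}) and the maximal theorem, its integral is at most $C\delta(\|\varphi\|_2+\|\nabla\varphi\|_{6/5})$. This proves (\ref{key}).

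The functions $\zeta$, $q$, $k$ and $kq$ are all admissible in (\ref{key}). In particular, by (\ref{neg}),
\begin{equation}\label{zb}
\|z\|_6+|\bar\Theta|\le C\delta .
\end{equation}

We now return to (\ref{ode}). From $u=U+w+z$, the definition of $W$, (\ref{ell}) and (\ref{LL}) we get, for $t<\theta$,
\[
|d_t'|\le|w(X_t)|+|z(X_t)|+Chd_t+C\omega(d_t).
\]
From $u=V+w$ and (\ref{V}),
\[
\nu\ell_t'=-\nu\Div w(X_t)-\big(F(X_t)-F(Y_t)\big)-\big(p(Z_t)-p(\tilde Z_t)\big)+\bar\Theta .
\]
Three terms need a comment. First, $|p(Z_t)-p(\tilde Z_t)|\le C|\ell_t|$. Second, (\ref{max}) and (\ref{push}) give
\[
\big\|1_{\{t<\theta\}}(F(X_t)-F(Y_t))\big\|_{L^2(\Pi)}\le C\|d_t\|_{L^6(\Pi)}\|\nabla F\|_3\le Ch\delta .
\]
Third, the bound $\omega(d_t)\le Nd_t+e^{-N}$ with $N=1+\log^+(1/\delta(t))$ gives $\|\omega(d_t)\|_{L^6(\Pi)}\le C\omega(\delta)$; this is trivially true if $\delta(t)=0$.

Using (\ref{push}), (\ref{zb}) and $W^{1,2}\subset L^6$ for the other terms, we arrive at
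\[
\delta(t)\le C\int_0^t\big(\|w\|_{1,2}+h\delta+\omega(\delta)\big)\,ds .
\]
Now $\delta(s)\le\sqrt s\Lambda(s)$, and so $\omega(\delta(s))\le\sqrt s\,(1+\log^+(1/s))\,\omega(\Lambda(s))$. Dividing by $\sqrt t$ and taking the supremum, we obtain
\begin{equation}\label{Lam}
\Lambda(t)\le C\Big(\int_0^t\|w\|_{1,2}^2\,ds\Big)^{1/2}+C\int_0^t\chi_1\,\omega(\Lambda)\,ds,
\end{equation}
where $\chi_1(s)=h(s)+\log^+(1/s)$ belongs to $L^1(0,T)$.

\subsection{The time derivative of the corrector}

Subtracting the equations (\ref{ren}) for $q(\vr)$ and $q(r)$, we get
\[
\partial_t\Theta+\Div(\Theta U)=-\Div\big(q(\vr)(w+z)\big)-G,\qquad G=k(\vr)\Div u-k(r)\Div U .
\]
Since $\Theta=\nu\Div z+\bar\Theta$, applying $\nu^{-1}\nabla\Delta^{-1}$ gives
\begin{equation}\label{zt}
\partial_tz+\mathbb Q(U\Div z)=-\nu^{-1}\mathbb Q\big(q(\vr)(w+z)+\bar\Theta U\big)-\nu^{-1}\nabla\Delta^{-1}G .
\end{equation}
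In particular $\partial_tz\in L^2(0,T;L^6)$, because $\Div z$ is bounded.

The term $\mathbb Q(U\Div z)$ contains a derivative of $z$, which is not controlled by $\delta$. This derivative cancels in the material derivative. Indeed,
\[
\Div(U\Div z)=\Div(U\cdot\nabla z+z\Div U-z\cdot\nabla U),
\]
and, $z$ being a gradient, $U\cdot\nabla z=\nabla(U\cdot z)-z_i\nabla U_i$. Therefore
\[
U\cdot\nabla z-\mathbb Q(U\Div z)=-\mathbb P(z_i\nabla U_i)-\mathbb Q(z\Div U-z\cdot\nabla U).
\]
The $L^\alpha$ norm of the right-hand side is at most $C\|z\|_6\|\nabla U\|_{\alpha_*}\le Ch\delta$.

As for $G$, relation (\ref{V}) gives
\[
G=k(\vr)\Div w+\nu^{-1}\Big[(k(\vr)-k(r))F+(kq)(\vr)-(kq)(r)-k(\vr)\bar\Theta\Big].
\]
By (\ref{neg}), (\ref{ell}), (\ref{key}) and (\ref{zb}), $\|G\|_{-1,6}\le C(\|w\|_{1,2}+h\delta)$. Going back to (\ref{zt}), we conclude that
\begin{equation}\label{zdot}
\|\partial_tz+U\cdot\nabla z\|_\alpha\le C\big(\|w\|_{1,2}+h\delta\big).
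\end{equation}

\subsection{Relative energy inequality}

Let $\ep>0$. By (\ref{Ut}), (\ref{Vb}) and (\ref{zt}),
\[
V\in W^{1,2}(\ep,T;L^\alpha)\cap L^2(\ep,T;W^{1,\alpha_*}),\qquad \Div V\in L^1(0,T;L^\infty).
\]
On the other hand,
\[
\vr u\in C_{\rm weak}([0,T];L^{\alpha'}),\qquad \vr u\otimes u\in L^2(0,T;L^{\alpha_*'}),\qquad p(\vr)\in L^\infty(0,T;L^1).
\]
Hence $V$ is an admissible test function in (\ref{mom}) on $[\ep,\tau]$, and $\frac12|V|^2$ is admissible in (\ref{con}). To see this, mollify $V$ in $x$ and pass to the limit, using dominated convergence for the pressure term. Together with (\ref{ren}) for $b=Q$, we obtain
\begin{align*}
\Big[\int\vr u\cdot V\Big]_\ep^\tau&=\int_\ep^\tau\!\!\int\Big(\vr u\cdot(\partial_tV+u\cdot\nabla V)+p(\vr)\Div V\Big)-\int_\ep^\tau\langle u,V\rangle,\\
\Big[\int\frac12\vr|V|^2\Big]_\ep^\tau&=\int_\ep^\tau\!\!\int\vr V\cdot(\partial_tV+u\cdot\nabla V),\\
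\Big[\int Q(\vr)\Big]_\ep^\tau&=-\int_\ep^\tau\!\!\int q(\vr)\Div u .
\end{align*}
We add the second identity to (\ref{en}) and subtract the other two. Then we use $\langle u,w\rangle=\langle w,w\rangle+\langle V,w\rangle$, formula (\ref{Vw}), and
\[
\partial_tV+u\cdot\nabla V=A+(w+z)\cdot\nabla V+(\partial_tz+U\cdot\nabla z).
\]
For a.a. $\tau$ and all $\ep\in(0,\tau)$, the result is
\begin{equation}\label{rei}
\E(\tau)+\int_\ep^\tau\langle w,w\rangle\,dt\le e(\ep)-\int_\ep^\tau(I_1+I_2+I_3+I_4)\,dt,
\end{equation}
where
\begin{align*}
I_1&=\int(\vr-r)A\cdot w, & I_2&=\int\vr\big((w+z)\cdot\nabla V\big)\cdot w,\\
I_3&=\int\vr(\partial_tz+U\cdot\nabla z)\cdot w, & I_4&=\int(p(\vr)-q(\vr))\Div V,
\end{align*}
and
\[
e(\ep)=E_0-\int\Big(\vr u\cdot V-\frac12\vr|V|^2+Q(\vr)\Big)(\ep).
\]

\medskip\noindent{\bf The initial term.}
Since $U$ is bounded in $W^{1,2}$ and $\alpha<6$, there are $\ep_n\to0$ with $U(\ep_n)\to U_*$ in $L^\alpha$. The weak continuity of $rU$ gives $\vr_0U_*=\vr_0u_0$. By (\ref{zb}), also $V(\ep_n)\to U_*$ in $L^\alpha$.

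Moreover, $(\vr u)(\ep_n)\rightharpoonup\vr_0u_0$ in $L^{\alpha'}$, while $\vr(\ep_n)\to\vr_0$ strongly in $L^1$ and weakly in $L^\beta$. Note that $\beta'=\alpha/2$, that $Q$ is Lipschitz, and that $Q(\vr_0)=P(\vr_0)$. It follows that $e(\ep_n)\to0$.

\medskip\noindent{\bf The remainder.}
In $I_1$ we write $\vr-r=(\zeta(\vr)-\zeta(r))+(\vr-\zeta(\vr))$, where $0\le\vr-\zeta(\vr)\le\vr1_{\{\vr>K\}}$. By (\ref{key}) and (\ref{bad}),
\begin{align*}
|I_1|&\le C\delta\|A\cdot w\|_{1,6/5}+\delta\|A\|_\infty\|\sqrt\vr w\|_2\\
&\le C\sqrt t\,\Lambda\big(\|A\|_{1,2}\|w\|_{1,2}+\|A\|_\infty\E^{1/2}\big).
\end{align*}
In $I_2$ we use (\ref{V}) for the part that is quadratic in $w$, and (\ref{Vb}), (\ref{zb}) for the rest:
\begin{align*}
|I_2|&\le2\|\nabla W\|_\infty\E+C\|\vr w\|_{\alpha'}\Big(\|w\|_6\|\nabla^2\Delta^{-1}q(\vr)\|_{\alpha_*}+\|z\|_6\|\nabla V\|_{\alpha_*}\Big)\\
&\le Ch\E+C\E^{1/2}\big(\|w\|_{1,2}+h\delta\big).
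\end{align*}
By (\ref{wb}) and (\ref{zdot}),
\[
|I_3|\le C\E^{1/2}\big(\|w\|_{1,2}+h\delta\big).
\]
By (\ref{res}), (\ref{Vb}) and (\ref{bad}),
\[
|I_4|\le Ch(\E+\delta^2).
\]

Put
\[
\chi_2(t)=h+t\|A\|_{1,2}^2+t^{1/2}\|A\|_\infty .
\]
It belongs to $L^1(0,T)$ by (\ref{h2}) and (\ref{hint}). We insert the above bounds in (\ref{rei}), absorb $\|w\|_{1,2}$ by Young's inequality and (\ref{wb}), and let $\ep=\ep_n\to0$. For a.a. $\tau$ this gives
\[
\E(\tau)+\int_0^\tau\|w\|_{1,2}^2\,dt\le C\int_0^\tau\chi_2(\E+\Lambda^2)\,dt .
\]
By Gronwall's lemma, for all $\tau\in[0,T]$,
\begin{equation}\label{D}
\int_0^\tau\|w\|_{1,2}^2\,dt\le C\int_0^\tau\chi_2\Lambda^2\,dt .
\end{equation}

\subsection{Application of Osgood's lemma}

Let $t_0\in[0,T]$ be the largest time such that $\Lambda=0$ on $(0,t_0)$, and suppose that $t_0<T$. As $\Lambda$ is nondecreasing, (\ref{Lam}) and (\ref{D}) give, for $t>t_0$,
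\[
\Lambda(t)\le C\Lambda(t)\Big(\int_{t_0}^t\chi_2\,ds\Big)^{1/2}+C\int_{t_0}^t\chi_1\,\omega(\Lambda)\,ds .
\]
For $t$ close to $t_0$, the first term on the right is absorbed. Since $\int_0^1d\xi/\omega(\xi)=\infty$, Osgood's lemma shows that $\Lambda$ vanishes slightly beyond $t_0$. This is a contradiction.

Hence $\delta=0$ on $(0,T)$. By (\ref{D}) and (\ref{zb}), $w=z=0$, so $u=U$. By (\ref{bad}) and (\ref{key}), $\vr=\zeta(\vr)=r$. We have proved the following.

\begin{Proposition}\label{P2}
A finite energy weak solution satisfying (\ref{beta}) coincides with any Hoff solution that has the same data, on their common interval of existence.
\end{Proposition}

\section{Conditional regularity}\label{scr}

Let $\{\vr,u\}$ be as in Theorem \ref{T2}. Its density is bounded, so (\ref{beta}) holds. Let $T^*$ be the supremum of those $\tau\le T$ for which $\{\vr,u\}$ is a Hoff solution on $[0,\tau]$. By Propositions \ref{P1} and \ref{P2}, $T^*>0$.

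\subsection{Energy bounds}

We claim that
\begin{equation}\label{H1}
\sup_{T^*/2\le t<T^*}\|u(t)\|_{1,2}<\infty .
\end{equation}
Under hypothesis (\ref{ser}), this follows from (\ref{E1}) and Gronwall's lemma.

If $\lambda<7\mu$, we verify (\ref{ser}) on $(T^*/2,T^*)$ by the computation of \cite{SWZ}. Choose $\sigma\in(3,4]$ such that $4\mu(\sigma-1)>(\mu+\lambda)(\sigma-2)^2$. Completing the square in $\Div u$ and using $|\nabla|u||\le|\nabla u|$, we get
\begin{align*}
\langle u,|u|^{\sigma-2}u\rangle&\ge\int|u|^{\sigma-2}\Big(\mu|\nabla u|^2+\Big[\mu(\sigma-2)-\frac{(\mu+\lambda)(\sigma-2)^2}4\Big]|\nabla|u||^2\Big)\\
&\ge c\int|u|^{\sigma-2}|\nabla u|^2
\end{align*}
for some $c>0$. By (\ref{ell}) and (\ref{Ut}), we may multiply the momentum equation by $|u|^{\sigma-2}u$ for $0<t<T^*$. The pressure is bounded, so Young's inequality gives
\[
\frac d{dt}\int\vr|u|^\sigma\le C\int|u|^{\sigma-2}\le C(1+\|u\|_2^2).
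\]
The right-hand side is integrable on $(0,T)$. Hence $\sqrt\vr u\in L^\infty(T^*/2,T^*;L^\sigma)$, and (\ref{H1}) again follows from (\ref{E1}).

\subsection{Continuation}

By (\ref{H1}), the time $T_0$ that Proposition \ref{P1} assigns to the data $\{\vr(t_1),u(t_1)\}$ can be taken independent of $t_1\in[T^*/2,T^*)$. Choose such a $t_1$ with $t_1+T_0>T^*$.

The energy \emph{equality} holds on $[0,t_1]$. Subtracting it from (\ref{en}), we see that $\{\vr,u\}$ is a finite energy weak solution on $[t_1,T]$ with the data $\{\vr(t_1),u(t_1)\}$. By Proposition \ref{P2}, it is a Hoff solution on $[t_1,T']$, where $T'=\min\{T,t_1+T_0\}$.

It is also a Hoff solution on $[0,t_2]$ for some $t_2>t_1$. The two intervals overlap, so (\ref{h1}) and (\ref{h2}) hold on $[0,T']$. By the definition of $T^*$, this forces $T'=T^*=T$. We have obtained the following.

\begin{Proposition}\label{P3}
Under the hypotheses of Theorem \ref{T2}, $\{\vr,u\}$ is a Hoff solution on the whole interval $[0,T]$.
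\end{Proposition}

\section{Conclusion}

Theorem \ref{T1} consists of Propositions \ref{P1} and \ref{P2}. Theorem \ref{T2} follows from Propositions \ref{P3} and \ref{P2}. A solution as in Corollary \ref{C1} satisfies (\ref{ser}) with $s=4$ and $\sigma=6$, so the corollary follows in three dimensions. A two-dimensional solution is regarded as a three-dimensional one with $u_3=0$ that does not depend on $x_3$.

We end with some remarks on the hypotheses. The condition $\beta>3/2$ means $\alpha<6$, which allows $\vr w$ to be paired with the derivative of the corrector. This is the same threshold as in the existence theory \cite{FNP}. For $\gamma\le3/2$ we do not know whether (\ref{beta}) can be dropped.

The last condition in (\ref{h2}) is used only on the set $\{\vr>K\}$, where the weak solution might concentrate. By Theorem \ref{T2} it is not an additional restriction, since it follows from (\ref{h1}).

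The periodic setting enters through the identity $\nu\Div z=\Theta-\bar\Theta$. Under no-slip boundary conditions the corrector acquires a boundary part, and that case is not covered here. Nor do we decide whether uniqueness persists after the hypotheses of Theorem \ref{T2} have failed.

\end{document}
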